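\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cj}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}[1]{\langle #1\rangle}

\begin{document}

\title[Rough multilinear singular integrals]{Rough multilinear singular integrals under the Grafakos--Stefanov condition}
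\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{Mathematics Subject Classification.} Primary 42B20; Secondary 42B25, 11B30.\\
\indent\emph{Key words and phrases.} Rough singular integrals, multilinear Hilbert transform, smoothing inequality, Gowers norms.}

\begin{abstract}
Let $\Omega$ be a finite measure on $\Sp^{mn-1}$ with total mass zero. We prove that the $m$-linear singular integral with kernel $\Omega(y/|y|)|y|^{-mn}$ and its maximal truncation map $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$, $p\ge1$, whenever $\Omega$ satisfies the logarithmic condition of Grafakos and Stefanov with a large enough exponent. This holds for all $m$ and $n$, and $\Omega$ may be carried by a curve or by a set of dimension zero. We also show that the $m$-linear Hilbert transforms satisfy H\"older type estimates on average over the slopes, for every measure of slopes obeying the same condition. The main ingredient is a smoothing inequality, which we prove by concatenation and degree lowering for Gowers norms.
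\end{abstract}

\maketitle

\section{Introduction}

Calder\'on and Zygmund \cite{CZ} proved that convolution with the kernel $\Omega(y/|y|)|y|^{-d}$ is bounded on $L^p(\R^d)$, $1<p<\infty$, if $\Omega\in L\log L(\Sp^{d-1})$ has mean zero. Theirs is a condition on the size of $\Omega$. The Fourier transform method of Duoandikoetxea and Rubio de Francia \cite{DR} led to a condition of a different nature, which only asks that $\Omega$ should not concentrate near hyperplanes. For a finite measure $\Omega$ on the closed unit ball of $\R^d$ and $\alpha>0$, put
\[
\|\Omega\|_{(\alpha)}=\sup_{|\zeta|=1}\int\Big(\log\frac{e}{|\theta\cdot\zeta|}\Big)^{\alpha}\,d|\Omega|(\theta).
\]

\begin{tha}[Grafakos and Stefanov \cite{GS}]
For each $1<p<\infty$ there is $\alpha$ with the following property. If $\Omega\in L^1(\Sp^{d-1})$ has mean zero and $\|\Omega\|_{(\alpha)}<\infty$, then the singular integral with kernel $\Omega(y/|y|)|y|^{-d}$ and its maximal truncation are bounded on $L^p(\R^d)$.
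\end{tha}

The multilinear theory goes back to Coifman and Meyer \cite{CM}. Let $m\ge2$, write $\theta=(\theta_1,\dots,\theta_m)\in(\R^n)^m$, and let $\Omega$ be a finite complex measure on $\Sp^{mn-1}$ with total mass zero. For $\vec f=(f_1,\dots,f_m)$ define
\[
T_\Omega^{a,b}\vec f(x)=\int_{\Sp^{mn-1}}\int_a^b\prod_{i=1}^mf_i(x-t\theta_i)\,\frac{dt}{t}\,d\Omega(\theta),\qquad
T_\Omega^*\vec f=\sup_{0<a<b<\infty}|T^{a,b}_\Omega\vec f\,|.
\]
Let $T_\Omega$ be the limit as $a\to0$ and $b\to\infty$. When $\Omega$ is a function, this is the usual rough $m$-linear singular integral written in polar coordinates. Our exponents will satisfy
\begin{equation}\label{exp}
1<p_1,\dots,p_m<\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_m}\le1.
\end{equation}

For $m=2$, Grafakos, He and Honz\'\i k \cite{GHH} obtained bounds when $\Omega\in L^q$ with $q\ge2$, and Grafakos, He and Slav\'\i kov\'a \cite{GHS} reached $q>4/3$. Under the latter assumption Grafakos, Wang and Xue \cite{GWX} proved sparse domination and weighted inequalities. They did so by playing the decay of the high frequency pieces of the kernel against a crude bound, and that scheme is our starting point. The restriction $q>4/3$ has since been removed.

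\begin{thb}[Dosidis and Slav\'\i kov\'a \cite{DS}]
If $\Omega\in L^q(\Sp^{mn-1})$ for some $q>1$ and $\Omega$ has mean zero, then $T_\Omega$ maps $L^{p_1}\times\dots\times L^{p_m}$ to $L^p$ for all exponents as in \eqref{exp}.
\end{thb}

The paper \cite{DS} also determines the optimal open range with $p<1$. The optimal open range of sparse bounds is found in \cite{CDY}, and logarithmic Orlicz classes are treated in \cite{DX,Cen}. All these hypotheses concern the size of $\Omega$. Directional conditions have been studied for bilinear operators by Dan, Qin and Xue \cite{DQX} and, on the line, by Dan and Xue \cite{DX}. We know of no analogue of Theorem A for general $m$ and $n$.

There are two obstacles. First, if $\Omega$ is only a measure, then $T_\Omega$ comes close to the $m$-linear Hilbert transform
\[
H_\theta\vec f(x)=\text{p.v.}\int_\R\prod_{i=1}^mf_i(x-t\theta_i)\,\frac{dt}t .
\]
This operator is understood for $m=2$ and $n=1$ \cite{LT,GL}. Recent preprints \cite{OA1,OA2} treat the triangular Hilbert transform and the trilinear transform with slopes $1,2,3$, but the general case is open. Averages of the related simplex transforms against angular densities are studied, for two or three functions, in \cite{DuR,LS}.

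Second, decay of the Fourier transform of a measure does not by itself make the associated multilinear average smoothing. The curve $e^y+e^z=1$ has nonvanishing curvature, yet $f(x)=e^{i\lambda e^x}$ satisfies $f(x+y)f(x+z)=f(x)$ along it for every $\lambda$; compare \cite{CZh}.

We show that Theorem A nevertheless holds in every dimension and for every degree of multilinearity.

\begin{theorem}\label{thm1}
Let $m\ge2$, $n\ge1$, and assume \eqref{exp}. There are $\alpha$ and $C$, depending only on $m,n,p_1,\dots,p_m$, such that
\[
\|T^*_\Omega\vec f\,\|_{L^p(\R^n)}\le C\|\Omega\|_{(\alpha)}\prod_{i=1}^m\|f_i\|_{L^{p_i}(\R^n)}
\]
for every finite complex measure $\Omega$ on $\Sp^{mn-1}$ with total mass zero. If $\|\Omega\|_{(\alpha)}<\infty$, then $T_\Omega\vec f$ exists almost everywhere and obeys the same bound.
\end{theorem}

The proof uses no cancellation between different directions at high frequencies, so the average over $\theta$ can be taken outside the norm. Let $H^*_\theta$ be the supremum of the moduli of the truncations of $H_\theta$ to $a<|t|<b$.

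\begin{theorem}\label{thm2}
Under the same assumptions, every probability measure $\mu$ on the unit ball of $\R^{mn}$ satisfies
\[
\Big(\int\|H^*_\theta\vec f\,\|_{L^p}^p\,d\mu(\theta)\Big)^{1/p}\le C\|\mu\|_{(\alpha)}\prod_{i=1}^m\|f_i\|_{L^{p_i}}.
\]
\end{theorem}

\begin{remark}\label{rem}
The quantity $\|\Omega\|_{(\alpha)}$ is finite for all $\alpha$ if $\Omega\in L^q$ with $q>1$. It is also finite for many singular measures, such as arc length on an arc of the curve $(s,s^2,\dots,s^{mn})$ projected to the sphere, and suitable measures on zero-dimensional Cantor subsets of that arc. The condition $p\ge1$ cannot be relaxed; see Section~\ref{sec6}. We do not compute $\alpha$, and we obtain no bound for an individual $H_\theta$.
\end{remark}

Both theorems rest on the following smoothing inequality. For a probability measure $\mu$ on the unit ball of $\R^{mn}$ put
\[
\epsilon_\mu(L)=\sup_{|\zeta|=1}\mu\{\theta:|\theta\cdot\zeta|\le1/L\},\qquad
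A_\theta\vec f(x)=\int_1^2\prod_{i=1}^mf_i(x-t\theta_i)\,\frac{dt}t.
\]

\begin{theorem}\label{thm3}
Let $m,n\ge1$ and assume \eqref{exp}. There are $c,C>0$, independent of $\mu$, such that if $\lambda\ge1$ and some $\widehat{f_j}$ is supported in $\{\lambda\le|\xi|\le4\lambda\}$, then
\[
\Big(\int\|A_\theta\vec f\,\|_{L^p}^p\,d\mu(\theta)\Big)^{1/p}\le C\big(\epsilon_\mu(\lambda^c)+\lambda^{-c}\big)^c\prod_{i=1}^m\|f_i\|_{L^{p_i}}.
\]
\end{theorem}

We record two consequences. The first concerns exceptional slopes and the second concerns variable kernels.

\begin{corollary}\label{cor1}
Assume \eqref{exp} and fix $f_i\in L^{p_i}(\R^n)$. The set of $\theta\in\Sp^{mn-1}$ with $H_\theta^*\vec f\notin L^p$ has Hausdorff dimension at most $mn-2$. If $n=1$, the set of $s>0$ with $H^*_{(s,s^2,\dots,s^m)}\vec f\notin L^p$ has Hausdorff dimension zero.
\end{corollary}

\begin{corollary}\label{cor2}
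Assume \eqref{exp}, and let $\mu$ be a probability measure on $\Sp^{mn-1}$. Let $\Omega_x=w(x,\cdot)\mu$, where $w$ is measurable, $\int w(x,\theta)\,d\mu(\theta)=0$ and $\|w(x,\cdot)\|_{L^{p'}(\mu)}\le1$ for every $x$. Then $x\mapsto T^*_{\Omega_x}\vec f(x)$ has $L^p$ norm at most $C\|\mu\|_{(\alpha)}\prod_i\|f_i\|_{L^{p_i}}$.
\end{corollary}

The proof of Theorem \ref{thm3} draws on several known ideas. Degree lowering for Gowers norms \cite{Gow} is due to Peluse \cite{Pel} and to Peluse and Prendiville \cite{PP}. Frantzikinakis \cite{Fra} turned it into a general criterion for joint ergodicity, and it gives smoothing along polynomial curves \cite{KMPWW}. Concatenation is due to Tao and Ziegler \cite{TZ}, and Lemma \ref{concat} is modelled on its quantitative forms \cite{PP,KKL}. The reduction of smoothing to a sublevel set estimate follows Christ \cite{Chr} and Christ, Durcik and Roos \cite{CDR}. We also use random translations, as in Stein \cite{St}.

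The new difficulty is that the available gain is only a power of $\log\lambda$. No power of the spatial scale may be lost, so frequencies cannot be pigeonholed. We let them vary arbitrarily from point to point, and we control them with the sublevel set estimate in Proposition \ref{sub}.

Section \ref{sec2} collects the facts about box norms that we need. The sublevel set estimate is proved in Section \ref{sec3} and Theorem \ref{thm3} in Section \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec5} and the corollaries in Section \ref{sec6}. We write $e(s)=e^{2\pi is}$, and $M$ is the Hardy--Littlewood maximal operator. The letters $c,C$ and the symbol $\lesssim$ refer to positive constants that may change from line to line and never depend on $\mu$, $L$ or the functions.

\section{Definitions and main lemmas}\label{sec2}

Let $\T=\R^n/10\Z^n$ with its Haar probability measure. Let $X=\T\times Z$, where $Z$ is any probability space, and let $\R^n$ act on $X$ by translating the first coordinate. The factor $Z$ allows us to absorb auxiliary random parameters into the space. A function is \emph{$1$-bounded} if its modulus is at most $1$, and $\cj$ denotes complex conjugation.

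For $h=(h_1,\dots,h_d)\in(\R^n)^d$ and $\omega\in\{0,1\}^d$, write $\omega\cdot h=\sum_j\omega_jh_j$ and $\sm h=\sum_jh_j$, and put
\[
\Delta_hf(x)=\prod_\omega\cj^{|\omega|}f(x+\omega\cdot h),\qquad \partial_h\xi(x)=\sum_\omega(-1)^{|\omega|}\xi(x+\omega\cdot h).
\]
Given two tuples $h^0,h^1$, let $h^\omega=(h_1^{\omega_1},\dots,h_d^{\omega_d})$.

Suppose that $h_1,\dots,h_d$ are independent random variables, that $h^0,h^1$ are independent copies of $h$, and that each $b_j$ is $1$-bounded and does not depend on $h_j$. Then $d$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\Big|\E_h\Phi(h)\prod_{j=1}^db_j(h)\Big|^{2^d}\le\E_{h^0,h^1}\prod_\omega\cj^{|\omega|}\Phi(h^\omega).
\end{equation}
By Jensen's inequality we may insert an average over further parameters in both expectations. When $d=0$, an application of \eqref{box} means that nothing is done.

For a positive semidefinite $n\times n$ matrix $\Sigma$, let $\gamma_\Sigma$ be the centered Gaussian measure with covariance $\Sigma$, and let $G_\Sigma f=\int f(\cdot+h)\,d\gamma_\Sigma(h)$. If $z=\Sigma^{1/2}w$, then computing with the density of the translated Gaussian gives
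\begin{equation}\label{gauss}
\|G_\Sigma f(\cdot+z)-G_\Sigma f\|_\infty\lesssim|w|\,\|f\|_\infty,\qquad \gamma_\Sigma(W)^2\le e^{|w|^2}\gamma_\Sigma(W-z)
\end{equation}
for all Borel sets $W$.

\begin{definition}
A \emph{list} is a tuple $\cC=(\Sigma_1,\dots,\Sigma_d)$ of positive semidefinite matrices. With independent $h_j$ of law $\gamma_{\Sigma_j}$, put
\[
[f]_\cC=\E_h\int_X\Delta_hf,\qquad \cD_\cC f(x)=\E_h\prod_{\omega\ne0}\cj^{|\omega|}f(x+\omega\cdot h).
\]
Thus $[f]_\cC=\int_X f\,\cD_\cC f$, and the order of the entries is irrelevant.
\end{definition}

We use three properties of these quantities.
\begin{itemize}
\item[(B1)] The map $f\mapsto[f]_\cC^{1/2^d}$ is a translation invariant seminorm, and
\[
\Big|\E_h\int_X\prod_\omega\cj^{|\omega|}f_\omega(x+\omega\cdot h)\,dx\Big|\le\prod_\omega[f_\omega]_\cC^{1/2^d}.
\]
\item[(B2)] Decreasing an entry of $\cC$ does not decrease $[f]_\cC$.
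\item[(B3)] If $d\ge2$ and $K\ge1$, multiplying an entry by $K$ decreases $[f]_\cC$ by a factor of at most $K^{n/2}$.
\end{itemize}
Property (B1) is the Gowers--Cauchy--Schwarz inequality, applied after writing each $h_j$ as a difference of two independent Gaussians. Property (B2) follows from Plancherel's theorem and the identity $[f]_\cC=\E\|G_{\Sigma_d/2}\Delta_{(h_1,\dots,h_{d-1})}f\|_2^2$. For (B3), note that $[f]_\cC$ is the $\gamma_{\Sigma_1}$-average of the nonnegative function $h_1\mapsto[\Delta_{h_1}f]_{(\Sigma_2,\dots,\Sigma_d)}$, and that $\gamma_{K\Sigma}\ge K^{-n/2}\gamma_\Sigma$.

In the next two lemmas the constants depend only on $n$, $N$ and the lengths of the lists.

\begin{lemma}\label{vn}
Let $d\ge2$, $b_1,\dots,b_d\in\R^n$ and $a:\{1,\dots,d\}\to\{1,\dots,N\}$. Let $f,g_1,\dots,g_d$ be $1$-bounded, and put
\[
\kappa=\Big|\int_X\int_{[0,1]^N}f(u)\prod_{j=1}^dg_j(u+t_{a(j)}b_j)\,dt\,du\Big|.
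\]
Then $[f]_{(b_1b_1^T,\dots,b_db_d^T)}\ge c\kappa^C$.
\end{lemma}

\begin{proof}
Let $\tau_1,\dots,\tau_d$ be independent centered real Gaussians of variance $r^2$. Replace $u$ by $u+\sum_j\tau_jb_j$ and each $t_a$ by $t_a-\sum_{a(j)=a}\tau_j$. On average this changes the integral by $O(r)$, which is at most $\kappa/2$ if $r=c\kappa$. The argument of $g_j$ now does not depend on $\tau_j$. By \eqref{box}, the list $(2r^2b_jb_j^T)_j$ gives $f$ a value of at least $(\kappa/2)^{2^d}$. Now apply (B3).
\end{proof}

\begin{lemma}\label{concat}
Let $\cC=(\Sigma_1,\dots,\Sigma_d)$ with $d\ge2$, and let $\cC'=(\Sigma_1',\dots,\Sigma'_{d'})$. Let $\cC''$ be obtained from $\cC$ by replacing $\Sigma_d$ with the $d'$ entries $\Sigma_d+\Sigma_j'$. If $f$ is $1$-bounded and $\kappa=|\int_X\cD_\cC f\,\overline{\cD_{\cC'}f}|$, then $[f]_{\cC''}\ge c\kappa^C$.
\end{lemma}

\begin{proof}
Let $h=(h_1,\dots,h_{d-1})$ be distributed according to $\cC_0=(\Sigma_1,\dots,\Sigma_{d-1})$. Then $\cD_\cC f=\E_hu_h\overline{b_h}$, where
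\[
u_h(x)=\prod_{0\ne\omega\in\{0,1\}^{d-1}}\cj^{|\omega|}f(x+\omega\cdot h),\qquad b_h=G_{\Sigma_d}\Delta_hf.
\]
By (B1) we have $[\cD_\cC f]_{\cC'}\ge c\kappa^C$, and hence $\E_h[u_h\overline{b_h}]_{\cC'}\ge c\kappa^C$.

Let $k$ be distributed according to $\cC'$, and let $y_\sigma$, $\sigma\in\{0,1\}^{d'}$, be independent with law $\gamma_{\Sigma_d}$. Then
\[
\Delta_kb_h=\E_y\Delta_hg_{k,y},\qquad g_{k,y}(x)=\prod_\sigma\cj^{|\sigma|}f(x+\sigma\cdot k+y_\sigma).
\]
For fixed $k$ and $y$, the expression $\E_h\int_X\Delta_ku_h\,\overline{\Delta_hg_{k,y}}$ has the form in (B1) for the list $\cC_0$. The function at the vertex $0$ is $\overline{g_{k,y}}$, and the others are $1$-bounded. Therefore
\[
\E_h[b_h]_{\cC'}=\E_{k,y}[g_{k,y}]_{\cC_0}\ge c\kappa^C.
\]

By \eqref{gauss}, passing from $\cC'$ to $\cC'_r=(\Sigma_j'+r^2\Sigma_d)_j$ changes $[b_h]_{\cC'}$ by $O(r)$. Choose $r=c\kappa^C$ so that the last lower bound survives. Since $b_h$ is an average of translates of $\Delta_hf$, (B1) gives
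\[
[f]_{(\cC_0,\cC'_r)}=\E_h[\Delta_hf]_{\cC_r'}\ge\E_h[b_h]_{\cC'_r}\ge c\kappa^C.
\]
By (B2) we may replace the entries of $\cC'_r$ with $r^2(\Sigma'_j+\Sigma_d)$. Then (B3) removes the factor $r^2$.
\end{proof}

The main estimate will be proved by contradiction, and it is convenient to fix the language for this now.

\begin{definition}[Asymptotic conventions]\label{asym}
Fix a nonprincipal ultrafilter on $\mathbb N$. Numbers, sets, functions and probability spaces depend on a suppressed index $\nu\in\mathbb N$, and assertions about them are required to hold for a set of $\nu$ in the ultrafilter. Dimensions, lengths of lists and the constants $c,C$ do not depend on $\nu$. We are given $0<\delta\le1/2$, $L\ge2$ and a probability measure $\mu$ on the unit ball of $\R^{mn}$ such that
\[
\epsilon+1/L\le\delta^\nu,\qquad\text{where }\epsilon=\epsilon_\mu(L).
\]
A number $a\ge0$ is \emph{significant} if $a\ge\delta^C$ for some $C$, and \emph{negligible} otherwise. It is \emph{moderate} if $a\le L^C$ for some $C$. A set is significant if its probability is.
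\end{definition}

Thus $\epsilon$ and $1/L$ are negligible, and reciprocals of significant numbers are moderate. We shall use the following observation twice. Let $N$ vectors be drawn independently from a distribution on a bounded subset of $\R^N$ which gives mass at most $\epsilon$ to the $1/L$-neighborhood of every hyperplane through $0$. Then, with probability at least $1-N\epsilon$, each vector is at distance more than $1/L$ from the span of the preceding ones, and so
\begin{equation}\label{basis}
\text{the vectors form a basis whose dual basis has norm }O(L^N).
\end{equation}

\section{Analysis of a sublevel set}\label{sec3}

The conventions of Definition \ref{asym} are in force in this section. Triples $(x,t,\theta)\in X\times[0,1]\times\R^{mn}$ are distributed according to $dx\,dt\,d\mu$.

\begin{proposition}\label{sub}
Let $\R^{mn}=V_1\oplus\dots\oplus V_k$ be an orthogonal decomposition into nonzero subspaces. Let $\xi_i:X\to V_i$ and $a_i:\R^{mn}\to\R^n$ be measurable, and let $R$ be moderate. Suppose that
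\begin{equation}\label{rel}
\Big|\theta\cdot\sum_{i=1}^k\xi_i\big(x+ta_i(\theta)\big)\Big|\le R
\end{equation}
on a significant set $S$. Then, for each $i$, there is a moderate $R'$ such that $|\xi_i(x+ta_i(\theta))|\le R'$ on a significant subset of $S$.
\end{proposition}

At $t=0$ the inequality \eqref{rel} would confine $\theta$ to a neighborhood of a hyperplane depending only on $x$, but $S$ need not come near $t=0$. We show instead that $\xi_k$ behaves like a polynomial, and then we lower its degree.

\begin{proof}
We argue by induction on $k$, for all spaces $X$ at once. By symmetry take $i=k$, and write $\xi=\xi_k$. Change variables to $u=x+ta_k(\theta)$ and put $b_j=a_j-a_k$. Let $R'$ be a median of $|\xi(u)|$ on $S$, and suppose that $R'$ is not moderate. After discarding at most half of $S$, we have $|\xi(u)|\ge R'$ on $S$.

If $k=1$, then $|\theta\cdot\xi(u)|\le|\xi(u)|/L$ on $S$. Hence $\Pb(S)\le\epsilon$, a contradiction. Now let $k\ge2$.

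\medskip
\noindent\textbf{Step 1. A choice of directions.}
Put $\kappa=\Pb(S)/3$ and
\[
\Theta_u=\big\{\theta:|\{t:(u,t,\theta)\in S\}|\ge\kappa\big\},\qquad E_0=\{u:\mu(\Theta_u)\ge\kappa\}.
\]
Then $\Pb(E_0)\ge\kappa$. Let $N=\dim V_k$, $K=n(k-1)+1$ and $J=KN$. Draw $\vartheta_1,\dots,\vartheta_J$ independently from $\mu$, and divide them into $K$ groups of size $N$. For $j<k$ and $I\subset\{1,\dots,J\}$ put
\[
B_j(I)=\Big\{\sum_{a\in I}s_ab_j(\vartheta_a):|s_a|\le1\Big\}.
\]
Let $\kappa'$ be a small constant multiple of $\kappa$. Let $E$ be the set of $u\in E_0$ such that
\begin{itemize}
\item[(i)] $\vartheta_a\in\Theta_u$ for all $a$;
\item[(ii)] $\mu\{\theta\in\Theta_u:b_j(\theta)\in B_j(I)\}\ge\kappa'$ whenever $j<k$ and $|I|=n+1$.
\end{itemize}

Fix $u\in E_0$ and put $q=\mu(\Theta_u)$, so that (i) has probability $q^J$. Among $n+1$ vectors of $\R^n$, one is a combination of the others with coefficients in $[-1,1]$. Hence, if (i) holds and (ii) fails for $(j,I)$, then for some $a\in I$ the sample $\vartheta_a$ lies in
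\[
\{\theta\in\Theta_u:b_j(\theta)\in B_j(I\setminus\{a\})\},
\]
and this set has measure less than $\kappa'$. The set is determined by the other samples. So the probability that (i) holds and (ii) fails is at most $C\kappa'q^{J-1}\le q^J/2$.

Moreover, apart from an event of negligible probability, the projections to $V_k$ of the samples in each group satisfy \eqref{basis}. We may therefore fix samples for which this holds and $E$ is significant. Note that $|\xi|\ge R'$ on $E$.

\medskip
\noindent\textbf{Step 2. Polynomial behavior.}
Call a set $E'\subset X$ \emph{$\cC$-rich} if, for some moderate $R_1$, the event
\begin{equation}\label{cube}
u+\omega\cdot h\in E'\ \text{ for all }\omega,\qquad|\partial_h\xi(u)|\le R_1
\end{equation}
is significant, where $h$ is distributed according to $\cC$. Let $v\in V_k$ be a centered Gaussian vector with covariance $R_1^{-2}I$, regarded as part of $Z$, and put $f(u,v)=\one_{E'}(u)e(v\cdot\xi(u))$. Then
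\[
[f]_\cC=\E_h\int_X\prod_\omega\one_{E'}(u+\omega\cdot h)\exp\big(-2\pi^2|\partial_h\xi(u)|^2/R_1^2\big)\,du.
\]
Since $e^{-L}$ is negligible, $E'$ is $\cC$-rich if and only if $[f]_\cC$ is significant for some moderate $R_1$.

Fix one of the groups. Let $\cC$ be the list of the matrices $b_j(\vartheta_a)b_j(\vartheta_a)^T$, with $j<k$ and $a$ in the group. If there is only one such matrix, list it twice. We claim that every significant $E'\subset E$ is $\cC$-rich.

For $u\in E'$, with probability at least $\kappa^N$ over $(t_a)\in[0,1]^N$ we have $(u,t_a,\vartheta_a)\in S$ for all $a$ in the group. Let $(\vartheta_a^*)$ be the basis of $V_k$ dual to the projections of these samples. On this event, \eqref{rel} and \eqref{basis} give
\[
\Big|\xi(u)+\sum_a\sum_{j<k}\big(\vartheta_a\cdot\xi_j(u+t_ab_j(\vartheta_a))\big)\vartheta_a^*\Big|\le R_1
\]
with $R_1$ moderate. The $v$-average of $e(v\cdot w)$ is positive, and it is $\gtrsim1$ if $|w|\le R_1$. So $f$ has a significant correlation of the type in Lemma \ref{vn}, with the functions $e\big((v\cdot\vartheta_a^*)(\vartheta_a\cdot\xi_j)\big)$. That lemma proves the claim.

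\medskip
\noindent\textbf{Step 3. Concatenation.}
Suppose that all significant subsets of $E$ are both $\cC$-rich and $\cC'$-rich, where $\cC$ has at least two entries. We claim that they are also $\cC''$-rich, with $\cC''$ as in Lemma \ref{concat}.

Let $E'\subset E$ be significant. There is a significant set $E''\subset E'$ of points $u$ at which \eqref{cube}, for the list $\cC$, has probability at least some fixed significant number. The set $E''$ is $\cC'$-rich. So, for a moderate $R_1$, the event that \eqref{cube} holds at the same point $u$ for both $h$ and $h'$ is significant, where $h'$ is distributed according to $\cC'$. On the other hand, $\int\cD_\cC f\,\overline{\cD_{\cC'}f}$ equals
\[
\E_{h,h'}\int_X\prod_{\omega\ne0}\one_{E'}(u+\omega\cdot h)\prod_{\omega'\ne0}\one_{E'}(u+\omega'\cdot h')\,
e^{-2\pi^2|\partial_h\xi(u)-\partial_{h'}\xi(u)|^2/R_1^2}\,du.
\]
This is therefore significant, and Lemma \ref{concat} proves the claim.

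Applying the claim to each entry of $\cC$ in turn, we obtain richness for the list of all sums $\Sigma+\Sigma'$ with $\Sigma\in\cC$ and $\Sigma'\in\cC'$. We combine the $K$ lists of Step 2 in this way. Each entry of the resulting list is a sum of $K$ terms, one from each group, and $n+1$ of these terms share the same index $j$. Thus $E$ is rich for a list $(\Sigma_1,\dots,\Sigma_s)$ in which every entry $\Sigma$ satisfies
\begin{equation}\label{dom}
\Sigma\ge\sum_{a\in I}b_j(\vartheta_a)b_j(\vartheta_a)^T\qquad\text{for some $j<k$ and some $I$ with }|I|=n+1.
\end{equation}

\medskip
\noindent\textbf{Step 4. Lowering the degree.}
We show that if $s\ge1$ and $E$ is rich for such a list, then it is rich for $(2\Sigma_1,\dots,2\Sigma_{s-1})$. The new list again satisfies \eqref{dom}. After $s$ repetitions we reach the empty list, for which richness says that $|\xi|$ is moderate somewhere on $E$. This contradiction will complete the proof.

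Let $(j,I)$ be as in \eqref{dom} for $\Sigma_s$, and write $h=(h_1,\dots,h_{s-1})$. For a significant set of $(u,h)$ we have $u+\sm h\in E$, and the set
\[
W_{u,h}=\{y:|\partial_h\xi(u+y)-\partial_h\xi(u)|\le R_1\}
\]
has $\gamma_{\Sigma_s}$-measure at least some fixed significant number. For each such $(u,h)$, property (ii) provides a set of $(t,\theta)$ of measure at least $\kappa\kappa'$ with
\[
(u+\sm h,t,\theta)\in S,\qquad b_j(\theta)\in B_j(I).
\]
For these $(t,\theta)$, \eqref{dom} gives $tb_j(\theta)=\Sigma_s^{1/2}w$ with $|w|^2\le n+1$. Let $y$ have law $\gamma_{\Sigma_s}$. By \eqref{gauss}, the set of $(u,t,\theta,y,h)$ such that
\begin{equation}\label{three}
u+\sm h\in E,\qquad(u+\sm h,t,\theta)\in S,\qquad tb_j(\theta)+y\in W_{u,h}
\end{equation}
is significant. By \eqref{box}, so is the set $S'$ of $(u,t,\theta,y,h^0,h^1)$ for which \eqref{three} holds with every $h^\omega$ in place of $h$.

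Put $\xi_i'(u)=\sum_\omega(-1)^{|\omega|}\xi_i(u+\sm{h^\omega})$. A term that does not depend on one of the variables cancels in an alternating sum, so $\sum_\omega(-1)^{|\omega|}\partial_{h^\omega}\xi=\pm\xi_k'$. Taking alternating sums of the third condition in \eqref{three} and of \eqref{rel}, we find that on $S'$
\begin{gather}
|\xi_k'(u)-\xi'_k(u+tb_j(\theta)+y)|\le2^sR_1,\label{move}\\
\Big|\theta\cdot\Big(\sum_{i<k}\xi_i'(u+tb_i(\theta))+\xi'_k(u+tb_j(\theta)+y)\Big)\Big|\le2^s(R+R_1).\notag
\end{gather}

Regard $(y,h^0,h^1)$ as part of $Z$. The last inequality is then an instance of \eqref{rel} with $k-1$ terms, in which the $j$th function is $\xi_j'+\xi'_k(\cdot+y)$ and takes values in $V_j\oplus V_k$. By induction this function is moderately bounded, at the point $u+tb_j(\theta)$, on a significant subset of $S'$. By orthogonality and \eqref{move}, the same is true of $\xi_k'(u)$. Since $\xi_k'(u)=\partial_{h^1-h^0}\xi(u+\sm{h^0})$ and all the points $u+\sm{h^\omega}$ lie in $E$, the set $E$ is $(2\Sigma_1,\dots,2\Sigma_{s-1})$-rich.
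\end{proof}

\section{Analysis of the single scale operator}\label{sec4}

Let $L\ge2$, $\epsilon=\epsilon_\mu(L)$ and $\eta=\epsilon+1/L$. Let $t$ be uniform on $[0,2]$, let $\tau$ be uniform on $[0,L^{-2}]$, and let $\theta$ have law $\mu$. For functions on $X$ or on $\R^n$, define
\[
\cA\vec f(x,t,\theta)=\E_\tau\prod_{i=1}^mf_i\big(x+(t+\tau)\theta_i\big),\qquad
\cA_v\vec f=\cA\big(f_1-f_1(\cdot+v),f_2,\dots,f_m\big).
\]
Norms of these functions are taken in the three variables $x,t,\theta$.

We first note a linear estimate. If $r>0$, $|v|\le rL^{-3}$ and $g=f-f(\cdot+v)$, then
\begin{equation}\label{lin}
\int\Big\|\frac1r\int_0^rg(\cdot+s\theta_1)\,ds\Big\|_2^2\,d\mu(\theta)\lesssim\eta\|f\|_2^2 .
\end{equation}
This follows from Plancherel's theorem. Indeed, if $|\xi|\le L^2/r$, then $|1-e(\xi\cdot v)|\lesssim1/L$. Otherwise $r|\xi\cdot\theta_1|\ge L$ outside a set of $\mu$-measure at most $\epsilon$.

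\begin{proposition}\label{torus}
Let $m\ge2$. There is $A=A(m,n)$ such that $\|\cA_v\vec f\|_1\le A\eta^{1/A}$ whenever $|v|\le L^{-A}$ and $f_1,\dots,f_m$ are $1$-bounded functions on $\T$.
\end{proposition}

If the proposition is false, then for each $\nu$ there is a counterexample with $A=\nu$. Put $\delta=\eta^{1/\nu}$, so that $\delta\le2/\nu$. We are then in the setting of Definition \ref{asym}, with $|v|\le L^{-\nu}$ and $\|\cA_v\vec f\|_1$ significant. We keep these conventions until the proposition is proved. Write $[F]_{s,\rho}$ for $[F]_\cC$ when $\cC$ consists of $s$ copies of $\rho^2I$.

\begin{lemma}\label{gowers}
Let $f_1,\dots,f_m$ be $1$-bounded functions on $X$ with $\|\cA\vec f\|_1$ significant, and let $1\le l\le m$. Then $[f_l]_{s,\rho}$ is significant for some $s=s(m,n)$ and some $\rho$ with $1/\rho$ moderate.
\end{lemma}

\begin{proof}
Choose a $1$-bounded $W(x,t,\theta)$ with $W\cA\vec f=|\cA\vec f|$. Put $\theta_0=0$ and $b_j(\theta)=L^{-2}(\theta_j-\theta_l)$ for $j\in\{0,\dots,m\}\setminus\{l\}$. For fixed $(t,\theta)$, apply Lemma \ref{vn} in the variable $\tau$, with $W(\cdot,t,\theta)$ as the function of index $0$. It shows that $\E[f_l]_\cC$ is significant for the random list $\cC=(b_j(\theta)b_j(\theta)^T)_j$.

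Now let $\cC$ be any random list for which $\E[f_l]_\cC$ is significant, and let $\cC'$ be an independent copy of it. By the Cauchy--Schwarz inequality,
\[
(\E[f_l]_\cC)^2\le\E\int_X\cD_\cC f_l\,\overline{\cD_{\cC'}f_l}.
\]
By Lemma \ref{concat}, we may replace any one entry of $\cC$ by its sums with all the entries of $\cC'$, and the expectation remains significant.

We repeat this operation. At every stage each entry is a sum of matrices $b_j(\vartheta)b_j(\vartheta)^T$ built from distinct independent samples $\vartheta$. We always operate on an entry with the fewest summands, and it is replaced by entries with more summands. After a number of steps depending only on $m$ and $n$, every entry has at least $mn$ summands, and $n$ of them share the same $j$.

The vectors $\theta_j-\theta_l$ satisfy the hypothesis of \eqref{basis}. Hence, outside an event of negligible probability, all entries are at least $\rho^2I$ with $1/\rho$ moderate. Now apply (B2).
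\end{proof}

\begin{definition}
A $1$-bounded function $g$ on $X$ is a \emph{local character} with frequency $\xi:X\to\R^n$ if there is a moderate $R\ge1$ such that, for every $y\in\R^n$, the identities
\[
g(x+y)=e(\xi(x)\cdot y)g(x),\qquad\xi(x+y)=\xi(x)
\]
hold outside a set of $x$ of measure at most $R|y|$.
\end{definition}

Local characters are preserved by products, conjugation and translation, even by vectors depending on the coordinate in $Z$. They are also preserved by multiplication with $1$-bounded functions of $\xi$.

A \emph{grid} is a partition of $[0,10)^n$ into congruent cubes whose side has a moderate reciprocal. Its \emph{cells} are the sets $I\times\{z\}\subset X$, with $I$ a cube of the grid. A function that equals $ae(\xi\cdot u)$ on each cell, where $|a|\le1$ and $\xi$ depend on the cell, is a local character.

\begin{lemma}\label{lower}
The following statements hold for $1$-bounded functions on any space $X$.
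\begin{itemize}
\item[$(P_l)$] Let $0\le l<m$, and let $f_{l+1},\dots,f_m$ be local characters. Suppose that the frequency of one of them has modulus at least $R'$ wherever that function is nonzero, and that $R'$ is not moderate. Then $\|\cA\vec f\|_1$ is negligible.
\item[$(D_l)$] Let $1\le l\le m$, and let $f_{l+1},\dots,f_m$ be local characters. If $\|\cA\vec f\|_1$ is significant, then it remains so when $f_l$ is replaced by a suitable local character with frequency zero.
\end{itemize}
\end{lemma}

\begin{proof}
Clearly $(D_l)$ and $(P_{l-1})$ together imply $(P_l)$. So it suffices to prove $(P_0)$, and to deduce $(D_l)$ from $(P_{l-1})$.

\medskip
\noindent\textbf{Step 1. Proof of $(P_0)$.}
Let $R$ be a common constant for the local characters, and put $r=1/(RL^3)$. Replacing $\tau$ by $\tau+\tau'$, with $\tau'$ uniform on $[0,r]$, changes $\cA\vec f$ by $O(1/L)$. Outside a set of $x$ of measure $O(1/L)$, this replacement multiplies the product defining $\cA\vec f$ by $e(\tau'\phi)$, where
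\[
\phi=\sum_{i=1}^m\theta_i\cdot\xi_i\big(x+(t+\tau)\theta_i\big).
\]
Averaging in $\tau'$, we obtain
\[
\|\cA\vec f\|_1\lesssim\frac1L+\Pb\Big(|\phi|\le L/r,\ \prod_if_i\big(x+(t+\tau)\theta_i\big)\ne0\Big).
\]
The variable $(t+\tau)/3$ has a bounded density on $[0,1]$. By Proposition \ref{sub}, with $k=m$ and $a_i(\theta)=3\theta_i$, the last probability is negligible.

\medskip
\noindent\textbf{Step 2. The dual function.}
Assume $(P_{l-1})$ and the hypotheses of $(D_l)$. Choose a $1$-bounded $W$ with $W\cA\vec f=|\cA\vec f|$. For $y=(t,\tau,\theta)$ put
\[
F_y(u)=W\big(u-(t+\tau)\theta_l,t,\theta\big)\prod_{i\ne l}f_i\big(u+(t+\tau)(\theta_i-\theta_l)\big),\qquad F=\E_yF_y.
\]
Then $\|\cA\vec f\|_1=\int f_lF$, so $\int\overline FF$ is significant. Hence $\|\cA\vec f\|_1$ remains significant when $f_l$ is replaced by $\overline F$. By Lemma \ref{gowers}, $[F]_{s,\rho}$ is significant with $1/\rho$ moderate.

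In Steps 3--5 we show that, if $s\ge2$, the same holds with $s-1$ in place of $s$ and a new $\rho$. By iteration, $[F]_{1,\rho}=\int F\,\overline{G_{\rho^2I}F}$ is then significant for some $\rho$ with $1/\rho$ moderate. The function $\overline{G_{\rho^2I}F}$ has Lipschitz constant $O(1/\rho)$. It therefore lies within $O(1/L)$ of a $1$-bounded function that is constant on the cells of some grid. This function is the replacement required in $(D_l)$.

\medskip
\noindent\textbf{Step 3. Correlation with local characters.}
Let $s\ge2$. By (B2) we may assume that $\rho\le1/L$. Let $h=(h_1,\dots,h_{s-2})$ have independent entries of law $\gamma_{\rho^2I}$. Let $\Phi_h$ be $\Delta_hF$ or its conjugate, whichever contains the factor $F(u+\sm h)$. Then $\kappa=\E_h[\Phi_h]_{2,\rho}$ is significant.

Take a grid whose side $\ell$ is comparable to $C\rho/\kappa$, with $C$ large. The four points in the definition of $[\Phi_h]_{2,\rho}$ lie in one cube with probability at least $1-\kappa/2$. In the contribution of a cell $I$, positivity lets us bound the two Gaussian densities, one after the other, by $C\rho^{-n}$. That contribution is thus at most
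\[
C\rho^{-2n}\|\widehat{\Phi_h\one_I}\|_{L^4(\R^n)}^4\le C(\ell/\rho)^{2n}\,\ell^n\sup_{\xi\in\mathbb Q^n}\big|\E_{u\in I}\Phi_h(u)e(\xi\cdot u)\big|^2.
\]
Consequently there are a significant $\kappa_1$ and a significant set of pairs $(I,h)$, called \emph{good}, for which
\begin{equation}\label{corr}
\big|\E_{u\in I}\Phi_h(u)e(\xi_h\cdot u)\big|\ge\kappa_1
\end{equation}
with some measurably chosen $\xi_h=\xi_h(I)$. On good pairs let $g_h(u)=ae(\xi_h\cdot u)$, where $|a|=1$ is chosen to make $\E_{u\in I}\Phi_hg_h$ positive. On the other pairs let $g_h=0$ and $\xi_h=0$. Then $\E_h\int\Phi_hg_h$ is significant.

\medskip
\noindent\textbf{Step 4. The frequencies have low rank.}
In $\Phi_h$, write $F(u+\sm h)=\E_yF_y(u+\sm h)$. Every other factor of $\Phi_h$ is independent of some $h_a$. By \eqref{box},
\[
\kappa_2=\Big|\E_{h^0,h^1}\int_X\E_y\Big(\prod_\omega\cj^{|\omega|}F_y(u+\sm{h^\omega})\Big)g(u)\,du\Big|,\qquad g=\prod_\omega\cj^{|\omega|}g_{h^\omega},
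\]
is significant.

Regard $(h^0,h^1)$ as part of $Z$. Then $\kappa_2\le\|\cA\vec f'\|_1$, where $f_l'=g$ and $f_i'=\prod_\omega\cj^{|\omega|}f_i(\cdot+\sm{h^\omega})$ for $i\ne l$. The functions $f'_l,\dots,f'_m$ are local characters, and $g$ has frequency
\[
\Xi=\sum_\omega(-1)^{|\omega|}\xi_{h^\omega}.
\]
Let $R'$ be the least number with $\Pb(g\ne0,\ |\Xi|\le R')\ge\kappa_2/2$. Replacing $g$ by $g\one_{\{|\Xi|\ge R'\}}$ lowers $\|\cA\vec f'\|_1$ by at most $\kappa_2/2$. So $R'$ is moderate, by $(P_{l-1})$.

Now fix a suitable $h^0$ and write $h=h^1$. For a significant set of good pairs $(I,h)$ we then have
\[
|\xi_h-\zeta_h|\le R',\qquad\zeta_h=\zeta_h^1+\dots+\zeta_h^{s-2},
\]
where each $\zeta_h^a$ is constant on cells and does not depend on $h_a$.

\medskip
\noindent\textbf{Step 5. Removing the frequencies.}
Refine the grid so that its side is at most $1/(L(1+R'))$. For the pairs just found, $e((\xi_h-\zeta_h)\cdot u)$ varies by $O(1/L)$ on each new cell $I'\subset I$. By \eqref{corr},
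\[
\E_h\E_{I'}\big|\E_{u\in I'}\Phi_h(u)e(\zeta_h\cdot u)\big|^2
\]
is significant. Expand the square as an average over $u,u'\in I'$. Apart from $F(u+\sm h)\overline{F(u'+\sm h)}$, every factor is independent of some $h_a$. By \eqref{box},
\[
\E_{h^0,h^1}\E_{I'}\big|\E_{u\in I'}F^\sharp(u)\big|^2,\qquad F^\sharp(u)=\prod_\omega\cj^{|\omega|}F(u+\sm{h^\omega}),
\]
is significant. Thus $F^\sharp$ has a significant correlation with a $1$-bounded function $b$ that is constant on the new cells.

Choose $\rho'\le\rho$ with $1/\rho'$ moderate and $\|b-G_{\rho'^2I/2}b\|_1\le1/L$. Then $\E\|G_{\rho'^2I/2}F^\sharp\|_2^2$ is significant. This quantity equals $[F]_\cC$, where $\cC$ consists of $s-2$ copies of $2\rho^2I$ and one copy of $\rho'^2I$. By (B2), $[F]_{s-1,\rho'}$ is significant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torus}]
Let $g=(f_1-f_1(\cdot+v))/2$, so that $\|\cA(g,f_2,\dots,f_m)\|_1$ is significant. By $(D_m),\dots,(D_2)$, we may assume that $f_2,\dots,f_m$ are local characters with frequency zero. Insert the shift $\tau'\in[0,r]$ as in Step 1 above. This gives
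\[
\|\cA(g,f_2,\dots,f_m)\|_1\lesssim\frac1L+\int\Big\|\frac1r\int_0^rg(\cdot+s\theta_1)\,ds\Big\|_2\,d\mu(\theta).
\]
Since $1/r$ is moderate and $|v|\le L^{-\nu}$, the right side is negligible by \eqref{lin}. This is a contradiction.
\end{proof}

From now on the asymptotic conventions are dropped. It remains to pass from bounded functions to H\"older exponents without losing a power of $L$.

\begin{proof}[Proof of Theorem \ref{thm3}]
By symmetry let $j=1$. We may take $A\ge5$. We shall prove that, on $\R^n$,
\begin{equation}\label{cont}
\|\cA_v\vec f\|_p\lesssim\eta^c\prod_i\|f_i\|_{p_i},\qquad|v|\le L^{-A}.
\end{equation}
Without the factor $\eta^c$, this holds for all $1\le p_i\le\infty$ with $p\ge1$, by H\"older's inequality. By interpolation it is therefore enough to treat $p=2$ when $m=1$, and $p=1$ when $m\ge2$. The first case is \eqref{lin}, so let $m\ge2$.

\medskip
\noindent\textbf{Step 1. Random translations.}
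We claim that $1$-bounded functions on $\R^n$ satisfy
\begin{equation}\label{L2}
\|\cA_v\vec f\|_2^2\lesssim\eta^c\sum_i\|f_i\|_1.
\end{equation}
For $x$ in a unit cube $J$, the value of $\cA_v\vec f$ depends only on the functions $f_i\one_{9J}$. After periodizing these and summing over $J$, it suffices to prove \eqref{L2} on $\T$.

On $\T$, Proposition \ref{torus} gives $\|\cA_v\vec g\|_2\lesssim\eta^c\prod\|g_i\|_\infty$. Interpolating with the trivial bound for $g_i\in L^{2m}$, we get
\[
\|\cA_v\vec g\|_2\lesssim\eta^c\prod_i\|g_i\|_{4m}.
\]
Let $V=\max_i\|f_i\|_1\le1$ and $N=\lceil1/V\rceil$. Apply the last estimate to
\[
g_i=\sum_{a=1}^N\varepsilon_{i,a}f_i(\cdot+z_a),
\]
where the $\varepsilon_{i,a}$ are independent random signs and the $z_a$ are independent uniform points of $\T$. By orthogonality of the signs, $\E\|\cA_v\vec g\|_2^2\ge N\|\cA_v\vec f\|_2^2$. Expanding the power gives $\E\|g_i\|_{4m}^{4m}\lesssim\sum_{b=1}^{4m}(NV)^b\lesssim1$. This proves \eqref{L2}.

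\medskip
\noindent\textbf{Step 2. A restricted estimate in $L^1$.}
Let $|f_i|\le\one_{E_i}$. Put $E=(E_1-v)\cup\bigcup_iE_i$ and $\rho=L^{-2}$. For $0<\kappa<1$ define
\begin{align*}
E^*&=\{u:|E\cap B(u,3\rho)|\ge\kappa|B(0,\rho)|\},\\
E^\circ&=\{u\in E:|E\cap B(u,2\rho)|<\kappa|B(0,\rho)|\}.
\end{align*}
Then $|E^*|\lesssim|E|/\kappa$. By the Cauchy--Schwarz inequality and \eqref{L2}, the region $x+t\theta_1\in E^*$ contributes $O(\kappa^{-1/2}\eta^c|E|)$ to $\|\cA_v\vec f\|_1$.

Outside that region, the point $x+(t+\tau)\theta_1$ can lie in $E$ only if it lies in $E^\circ$. So the remaining contribution is at most
\[
2\iint\one_{E^\circ}(u)\one_E(u+y)\,d\sigma(y)\,du,
\]
where $\sigma$ is the law of $(t+\tau)(\theta_2-\theta_1)$. Integrating first in $t$ gives $|\widehat\sigma(\xi)|\lesssim\epsilon+L/|\xi|$. By Plancherel's theorem, replacing $\one_{E^\circ}$ with its averages over balls of radius $\rho$ causes an error $O((\epsilon+L\rho)|E|)=O(\eta|E|)$. These averages are at most $\kappa$.

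Choosing $\kappa$ to be a small power of $\eta$, and recalling the trivial bounds, we obtain
\begin{equation}\label{restr}
\|\cA_v\vec f\|_1\lesssim\min\big(\eta^c\max_i|E_i|,\ \min_i|E_i|\big).
\end{equation}

\medskip
\noindent\textbf{Step 3. Conclusion.}
Let $\sum1/p_i=1$ and $\beta=\frac12\min_i1/p_i$. Using decreasing rearrangements, write
\[
f_i=\sum_{l\in\Z}a_{i,l}2^{-l/p_i}f_{i,l},
\]
where $f_{i,l}$ is $1$-bounded, its support has measure at most $2^l$, and $\|(a_{i,l})_l\|_{\ell^{p_i}}\lesssim\|f_i\|_{p_i}$. The geometric mean of the two bounds in \eqref{restr}, with weights $\beta$ and $1-\beta$, gives
\[
\|\cA_v\vec f\|_1\lesssim\eta^{c\beta}\sum_{l_1,\dots,l_m}2^{-\beta(\max l_i-\min l_i)}\prod_i|a_{i,l_i}|\lesssim\eta^{c\beta}\prod_i\|f_i\|_{p_i}.
\]
This proves \eqref{cont}.

Finally, let $\widehat{f_1}$ be supported in $\{\lambda\le|\xi|\le4\lambda\}$, and take $L=\lambda^{1/A}$. We may assume that $L\ge2$. Let $v_a$ be the $a$th coordinate vector divided by $10\lambda$. A smooth partition of unity on the annulus gives
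\[
f_1=\sum_{a=1}^n\big(g_a-g_a(\cdot+v_a)\big),\qquad\|g_a\|_{p_1}\lesssim\|f_1\|_{p_1}.
\]
Hence \eqref{cont} holds with $\cA$ in place of $\cA_v$. Translating the measure $\one_{[1,2]}\,dt/t$ by $\tau$ changes it by $O(L^{-2})$ in total variation. So $A_{-\theta}\vec f$ differs from $\int_1^2\cA\vec f(\cdot,t,\theta)\,dt/t$ by $O(L^{-2}\prod\|f_i\|_{p_i})$ in $L^p$. Since $\epsilon_\mu$ is unchanged when $\mu$ is reflected, the theorem follows.
\end{proof}

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

Let $P_k$ be the Fourier multiplier operator with symbol $\varphi(2^{-k}\xi)$, where $\varphi$ is smooth, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Put $Q_k=P_k-P_{k-1}$. We use two known estimates.

The first is the shifted square function estimate \cite{Mus,DS}: for $1<r<\infty$ and $y\in\R^n$,
\begin{equation}\label{shift}
\Big\|\Big(\sum_k|Q_kf(\cdot-2^{-k}y)|^2\Big)^{1/2}\Big\|_r\lesssim\log(2+|y|)\|f\|_r.
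\end{equation}
The second concerns finitely many functions $u_k$ with $\widehat{u_k}$ supported in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$. For $1\le p<\infty$,
\begin{equation}\label{lac}
\Big\|\sup_{K\le K'}\Big|\sum_{k=K}^{K'}u_k\Big|\Big\|_p\lesssim\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
Indeed, when $k$ runs over one residue class modulo $6$, we have $\sum_{k\le K}u_k=P_{K+2}\sum_ku_k$ for $K$ in that class. So \eqref{lac} follows from the maximal and square function characterizations of $H^p$; see \cite[Chapter 2]{Gra}.

Define
\[
B_{k,\theta}\vec f(x)=\int_1^2\Big(\prod_{i=1}^mf_i(x-2^{-k}t\theta_i)-\prod_{i=1}^mP_kf_i(x)\Big)\frac{dt}t,\qquad
\mathcal B_\theta\vec f=\sup_{K\le K'}\Big|\sum_{k=K}^{K'}B_{k,\theta}\vec f\,\Big|.
\]

\begin{proposition}\label{master}
Assume \eqref{exp}. If $\alpha$ is large enough, then every probability measure $\mu$ on the unit ball of $\R^{mn}$ satisfies
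\[
\|\mathcal B_\theta\vec f\,\|_{L^p(dx\,d\mu)}\lesssim\|\mu\|_{(\alpha)}\prod_i\|f_i\|_{p_i}.
\]
\end{proposition}

\begin{proof}
We may restrict $k$ to a finite range. By density we may also assume that the $f_i$ are Schwartz functions whose Fourier transforms have compact support away from the origin.

Put $D_{k,y}f(x)=f(x-2^{-k}y)-P_kf(x)$. Expanding the first product in $B_{k,\theta}$ gives
\begin{equation}\label{expand}
B_{k,\theta}\vec f=\sum_{\emptyset\ne S\subset\{1,\dots,m\}}\ \sum_{s\in\Z^S}U^S_{k,s}\prod_{i\notin S}P_kf_i,
\end{equation}
where
\[
U^S_{k,s}=\int_1^2\prod_{i\in S}D_{k,t\theta_i}Q_{k+s_i}f_i\,\frac{dt}t.
\]
Let $1/p_S=\sum_{i\in S}1/p_i$. Let $N^S_s$ be the norm of $(U^S_{k,s})_k$ in $L^{p_S}(dx\,d\mu;\ell^1)$ if $|S|\ge2$, and in $L^{p_S}(dx\,d\mu;\ell^2)$ if $|S|=1$.

\medskip
\noindent\textbf{Step 1. A bound without decay.}
Put $w_s=2^s$ for $s\le0$ and $w_s=1+s$ for $s>0$. For $|y|\le2$ and $1<r<\infty$ we have
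\[
\Big\|\Big(\sum_k|D_{k,y}Q_{k+s}f|^2\Big)^{1/2}\Big\|_r\lesssim w_s\|f\|_r.
\]
For $s\ge2$ this is \eqref{shift}, because $P_kQ_{k+s}=0$. For $s\le1$ it follows from the pointwise bound $|D_{k,y}Q_{k+s}f|\lesssim2^sM(Q_{k+s}f)$ and the Fefferman--Stein inequality. The inequalities of Cauchy--Schwarz, H\"older and Minkowski now give
\begin{equation}\label{crude}
N^S_s\lesssim\prod_{i\in S}w_{s_i}\|f_i\|_{p_i}
\end{equation}
whenever $1<p_i<\infty$ and $p_S\ge1$.

\medskip
\noindent\textbf{Step 2. A bound with decay.}
Suppose that $\sigma=\max_is_i=s_j\ge2$. Take all $p_i$, $i\in S$, equal to $r=\max(2,|S|)$, and put $u_i=Q_{k+s_i}f_i$. Since $P_ku_j=0$, the function $U^S_{k,s}$ is a signed sum of the terms
\[
\prod_{i\in S\setminus S'}P_ku_i(x)\int_1^2\prod_{i\in S'}u_i(x-2^{-k}t\theta_i)\,\frac{dt}t,\qquad j\in S'\subset S.
\]
The projection $\mu'$ of $\mu$ to the coordinates in $S'$ satisfies
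\[
\epsilon_{\mu'}(L)\le\epsilon_\mu(L)\le\|\mu\|_{(\alpha)}(\log eL)^{-\alpha}.
\]
After rescaling, Theorem \ref{thm3} applies to $\mu'$ with $\lambda=2^{\sigma-1}$. It gives
\[
\|U_{k,s}^S\|_{L^{r/|S|}(dx\,d\mu)}\lesssim\|\mu\|_{(\alpha)}\sigma^{-c\alpha}\prod_{i\in S}\|Q_{k+s_i}f_i\|_r,
\]
where $c$ does not depend on $\alpha$. Since $r\ge2$, we have $\sum_k\|Q_kf\|_r^r\lesssim\|f\|_r^r$. Summing in $k$ therefore yields
\[
N_s^S\lesssim\|\mu\|_{(\alpha)}\sigma^{-c\alpha}\prod_{i\in S}\|f_i\|_r
\]
at these exponents.

Every tuple $(1/p_i)_{i\in S}$ allowed in \eqref{crude} is a proper convex combination of $(1/r,\dots,1/r)$ and another allowed tuple. By multilinear complex interpolation there is $\beta\in(0,1)$, independent of $\alpha$, such that at the given exponents
\[
N^S_s\lesssim\|\mu\|_{(\alpha)}\sigma^{-c\beta\alpha}\prod_{i\in S}w_{s_i}^{1-\beta}\|f_i\|_{p_i}.
\]
Choose $\alpha$ with $c\beta\alpha>2m+2$ for every $S$. Using \eqref{crude} when $\sigma\le1$, we conclude that
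\begin{equation}\label{sum}
\sum_{s\in\Z^S}\big(1+\max_i|s_i|\big)N_s^S\lesssim\|\mu\|_{(\alpha)}\prod_{i\in S}\|f_i\|_{p_i}.
\end{equation}

\medskip
\noindent\textbf{Step 3. Summation.}
The terms of \eqref{expand} with $|S|\ge2$ are summed absolutely, using \eqref{sum} and $|P_kf_i|\lesssim Mf_i$.

Let $S=\{j\}$, and fix $s_0$ with $2^{s_0}\ge8m$. For each $s$, replace $\prod_{i\ne j}P_kf_i$ by $\prod_{i\ne j}P_{k+s-s_0}f_i$. The $\ell^2$ norm in $k$ of the difference is at most
\[
C(1+|s|)\sum_{l\ne j}\Big(\sum_k|Q_kf_l|^2\Big)^{1/2}\prod_{i\ne j,l}Mf_i.
\]
So the resulting error is summed absolutely, by the Cauchy--Schwarz inequality and \eqref{sum}.

After the replacement, the $k$th term has Fourier support in $\{2^{k+s-2}\le|\xi|\le2^{k+s+2}\}$. Apply \eqref{lac} for each $\theta$ and $s$. The contribution of $s$ is then $O(N^S_s\prod_{i\ne j}\|f_i\|_{p_i})$, and \eqref{sum} completes the proof.
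\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Write $|\vec f\,|=(|f_1|,\dots,|f_m|)$. An interval $[a,b]$ is a union of consecutive intervals $[2^{-k},2^{1-k}]$ and at most two parts of such intervals. The integral of $\prod_i|f_i(x-t\theta_i)|$ against $dt/t$ over any one such interval is at most $\mathcal B_\theta|\vec f\,|+C\prod_iMf_i$. Put
\[
\mathcal S_\theta\vec f=\mathcal B_\theta\vec f+2\mathcal B_\theta|\vec f\,|+C\prod_iMf_i.
\]
By Proposition \ref{master},
\begin{equation}\label{S}
\|\mathcal S_\theta\vec f\,\|_{L^p(dx\,d\mu)}\lesssim\|\mu\|_{(\alpha)}\prod_i\|f_i\|_{p_i}.
\end{equation}
The term subtracted in $B_{k,\theta}$ does not depend on $\theta$, so it disappears on integration against a measure of total mass zero. Hence
\begin{equation}\label{point}
T_\Omega^*\vec f\le\int\mathcal S_\theta\vec f\,d|\Omega|(\theta),\qquad H_\theta^*\vec f\le\mathcal S_\theta\vec f+\mathcal S_{-\theta}\vec f.
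\end{equation}
Theorem \ref{thm2} follows from \eqref{S} for $\mu$ and for its reflection. The estimate in Theorem \ref{thm1} follows from Minkowski's inequality and \eqref{S}, with $\mu$ equal to $|\Omega|$ divided by its total mass. Finally, $T_\Omega^{a,b}\vec f$ converges everywhere when the $f_i$ are Schwartz functions. The maximal estimate then gives almost everywhere convergence in general.
\end{proof}

\section{Derivation of the corollaries}\label{sec6}

\begin{proof}[Proof of Corollary \ref{cor1}]
The exceptional sets are Borel. By Theorem \ref{thm2}, they carry no probability measure with $\epsilon_\mu(L)\lesssim L^{-a}$ for some $a>0$.

Suppose that the first set has dimension greater than $mn-2$. By Frostman's lemma it carries a probability measure with $\mu(B(\theta,r))\lesssim r^{b}$ for some $b>mn-2$. The $r$-neighborhood of an equator is covered by $O(r^{2-mn})$ balls of radius $r$. So $\epsilon_\mu(L)\lesssim L^{mn-2-b}$, a contradiction.

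Suppose that the second set has positive dimension. Take a Frostman measure of exponent $b>0$ on a compact part of it. For $|\zeta|=1$, the set where $|\sum_i\zeta_is^i|\le r$ meets this part within $O(1)$ intervals of length $O(r^{1/m})$. Push the measure forward to the curve and dilate it into the unit ball, which does not affect $H^*_\theta$. Then $\epsilon_\mu(L)\lesssim L^{-b/m}$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By \eqref{point} and H\"older's inequality, $T^*_{\Omega_x}\vec f(x)\le\|\mathcal S_\theta\vec f(x)\|_{L^p(d\mu)}$. Now use \eqref{S}.
\end{proof}

It remains to justify the assertion in Remark \ref{rem} that the estimate of Theorem \ref{thm1} fails for $p<1$, whatever $\alpha$ is. Let $u$ be a unit vector in $\R^n$ and put $\theta^*=m^{-1/2}(u,\dots,u)$. Let $\Omega$ be the normalized surface measure on the cap of radius $\rho$ about $\theta^*$, minus its reflection. Then $\|\Omega\|_{(\alpha)}\lesssim\log^\alpha(1/\rho)$ for small $\rho$.

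Take $f_i=\one_{B(0,10\rho)}$. On the $\rho$-neighborhood of the segment $\{tm^{-1/2}u:1\le t\le2\}$ the reflected cap contributes nothing, and $T_\Omega\vec f\gtrsim\rho$. This neighborhood has measure comparable to $\rho^{n-1}$. Hence
\[
\|T_\Omega\vec f\,\|_p\gtrsim\rho^{1-1/p}\prod_i\|f_i\|_{p_i}.
\]
If $p<1$, the factor $\rho^{1-1/p}$ exceeds every power of $\log(1/\rho)$ as $\rho\to0$.

\end{document}
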